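# Johnson's question and chromatic convergence for spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every prime $p$ and every space $X$, the annihilator of a nonzero class in $BP_n(X)$ is contained in $(p,v_1,\dots,v_{n-1})$. In particular the class is not $v_n$-torsion, which answers a question of D. C. Johnson. We also prove that the chromatic tower of every suspension spectrum converges, which answers a question of Barthel.

## 1. Introduction

Fix a prime $p$. Write $BP_*=\mathbb Z_{(p)}[v_1,v_2,\dots]$ with Hazewinkel's generators, $v_0=p$, and $I_n=(v_0,\dots,v_{n-1})$. Let $L_n$ be localization at the Johnson–Wilson theory $E(n)$.

### Johnson's question

Johnson asked whether a nonzero class in $BP_n(X)$, for a space $X$, can be killed by a power of $v_n$. This is the first problem on unstable homotopy theory in Hovey's list [Ho].

The best previous result that I know of is the Ravenel–Wilson solution of the Conner–Floyd conjecture [RW] (see also [JW]): the fundamental class in $BP_nK(\mathbb Z/p,n)$ has annihilator $I_n$. This settles the question for classes with nonzero image in $H_n(X;\mathbb F_p)$. Boardman, Johnson and Wilson [BJW] found unstable restrictions on $BP$-*cohomology*, but, as Hovey notes, their theory did not resolve the question.

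**Theorem A.** *Let $X$ be any space, let $n\ge1$ and $k\le n$, and let $0\ne x\in BP_k(X)$. Then $\operatorname{Ann}(x)\subseteq I_n$. In particular $v_n^bx\neq0$ for all $b$. Moreover, $x$ has nonzero image in $E(n)_k(X)$.*

The fundamental classes of $K(\mathbb Z/p,n)$ and $K(\mathbb Z/p,n+1)$ show that both the ideal and the range are best possible.

### Chromatic convergence

Hopkins and Ravenel proved that $Y\simeq\operatorname{holim}L_nY$ for finite $p$-local spectra $Y$ [Ra2], and that suspension spectra satisfy the weaker condition of being harmonic [HR]. Barthel [Ba] proved convergence for connective spectra of finite projective $BP$-dimension. That hypothesis already fails for $K(\mathbb Z,3)$. He left the case of general suspension spectra open, and suspected that there are counterexamples.

**Theorem B.** *Let $X$ be any pointed space and $Y=\Sigma^\infty X_{(p)}$. Then $Y\to\operatorname{holim}_nL_nY$ is an equivalence. Moreover, $\pi_kY\to\pi_kL_nY$ is injective for $k<n$.*

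### Method

Homology classes of spaces have no universal example. Rozhdestvenskii [Ro], studying Steenrod's realization problem, gets around this by combining two dualities. Spanier–Whitehead duality handles the stable computations, and Brown–Comenetz duality turns the unstable question into one about cohomology classes.

We apply this idea to Johnson's question. Put
$$\nu_j=\frac{p^j-1}{p-1},\qquad \Gamma_0=\mathrm{id},\qquad \Gamma_m=\operatorname{fib}(\mathrm{id}\to L_{m-1}).$$
Up to a shift, the Brown–Comenetz dual of $BP\langle n-1\rangle$ is $\Gamma_nBP\langle n-1\rangle$ (compare Mahowald–Rezk [MR]). Under this duality, homological degree $n$ becomes cohomological degree $2\nu_n$, which is exactly the end of the range of Wilson's splitting theorem. Theorem A thus reduces to the following version of Wilson's theorem with supports.

**Theorem C.** *For a finite connected complex $X$ and $n\geq1$, the map of reduced cohomology groups*
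$$(\Gamma_nMU_{(p)})^k(X)\to(\Gamma_nBP\langle n-1\rangle)^k(X)$$
*is onto for $k\le2\nu_n$.*

To prove it, we use the Tate diagonal to construct a refined power operation on $L_mMU$-cohomology (§3). The operation is modelled on Quillen's argument [Q] and Vishik's symmetric operations [V]. With it we extend the unstable filtration theorem [BJW, Theorem 21.12] to subquotients of $L_mMU$-cohomology (§4). Sechin [S] used symmetric operations in a similar way in algebraic cobordism. Theorems C, A and B are proved in §§5, 6 and 7.

## 2. Preliminaries

All spectra are $p$-local, and $MU$ means $MU_{(p)}$. From now on homology and cohomology are reduced. Unless stated otherwise, $X$ is a finite connected pointed complex, with Spanier–Whitehead dual $DX$.

Let $\Lambda=MU^*$. Modules are graded cohomologically, so $|v_j|=-2(p^j-1)$. Unmarked tensor products are over $\Lambda$. Quillen's ring map $BP\to MU$ makes $\Lambda$ a polynomial ring $BP^*[\chi_i]$, and $MU_*Z=\Lambda\otimes_{BP^*}BP_*Z$. We also write $I_j$ for the corresponding ideal of $\Lambda$, and we put $\Lambda/I_m^\infty=\Lambda/(v_0^\infty,\dots,v_{m-1}^\infty)$.

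We use the following published results.

**(F1)** (Landweber [L].) The element $v_j$ is primitive modulo $I_j$. An invariant ideal strictly containing $I_j$ contains a power of $v_j$. For a finite spectrum $Z$, the module $MU_*Z$ has a finite filtration whose quotients are shifts of modules $\Lambda/I_j$, with $0\le j<\infty$.

**(F2)** (Wilson [W, §5].) The map $BP^k(X)\to BP\langle n-1\rangle^k(X)$ is onto for $k\le2\nu_n$.

**(F3)** (Ravenel and Hopkins–Ravenel [Ra1, §6], [Ra2, Chapters 7–8].) The functor $L_m$ is smashing. We have $\pi_*\Sigma^m\Gamma_mMU=\Lambda/I_m^\infty$, and the natural maps form cofibre sequences of $MU$-modules
$$\Gamma_{m+1}MU\to\Gamma_mMU\to v_m^{-1}\Gamma_mMU .$$
The spectrum $L_mS$ lies in the thick subcategory generated by $MU$-module spectra.

**(F4)** ([EKMM, IV.4].) For an $MU$-module $E$ and a spectrum $Z$ there are spectral sequences
$$\operatorname{Tor}^\Lambda(E_*,MU_*Z)\Rightarrow E_*Z,\qquad \operatorname{Ext}_\Lambda(MU_*Z,E_*)\Rightarrow E^*Z .$$
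The first converges strongly. We use the second only for finite $Z$, where it has finitely many nonzero lines by (F1).

The Koszul resolution of $\Lambda/I_j$ gives:

**(F5)** If $j\le m$, then $\operatorname{Ext}^s_\Lambda(\Lambda/I_j,\Lambda/I_m^\infty)$ vanishes for $s>0$, and for $s=0$ it is a shift of $\Lambda/(I_j,v_j^\infty,\dots,v_{m-1}^\infty)$. If $j>m$, it vanishes unless $s=j-m$. In that case it is $\operatorname{Ext}^j_\Lambda(\Lambda/I_j,\Lambda)$, a shift of $\Lambda/I_j$.

Call a graded $\Lambda$-module *small* if it vanishes in large degrees and is finitely generated over $\mathbb Z_{(p)}$ in each degree. Small modules are closed under subquotients and extensions. The module $MU^*X$ is small.

Put $M_m=(\Gamma_mMU)^*(X)$, and let $T_m\subseteq M_m$ be the $v_m$-power torsion. By (F3), $T_m$ is the image of $M_{m+1}\to M_m$.

**Lemma 2.1.**

(a) *The module $T_m$ is small.*

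(b) *For large $m$, the module $M_m$ has a finite filtration whose quotients are shifts of modules $\Lambda/(I_j,v_j^\infty,\dots,v_{m-1}^\infty)$ with $j\le m$.*

*Proof.* By (F1) and (F5), $\operatorname{Ext}^s_\Lambda(MU_*X,\Lambda/I_m^\infty)$ is small for $s>0$. By (F4), the edge map
$$M_m\to\operatorname{Hom}_\Lambda(MU_*X,\pi_*\Gamma_mMU)$$
therefore has small kernel. Its target has no $v_m$-torsion, which proves (a).

Now let $m$ be at least as large as every $j$ occurring in a Landweber filtration of $MU_*X$. Then the higher Ext groups of all the filtration quotients vanish. So the edge map is an isomorphism, and (b) follows from (F5). ∎

## 3. A power operation on localized cobordism

### The coefficient ring

Let $F$ be the formal group law of $MU$, let $|t|=2$, and put
$$q=[p](t)/t,\qquad w=\prod_{i=1}^{p-1}[i](t)=(p-1)!\,t^{p-1}+\cdots .$$
The series $q$ has constant term $p$. Modulo $I_j$ its lowest term is $v_jt^{p^j-1}$.

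Using trivial group actions, form the commutative $MU$-algebra
$$\mathcal P=MU^{hC_p}\times_{MU^{tC_p}}MU^{tS^1}.$$
Its coefficient ring $\mathcal P^*$ consists of the pairs
$$(f,g)\in\Lambda[[t]]/[p](t)\ \times\ \Lambda((t))$$
that agree in $\Lambda((t))/[p](t)$. There are $\Lambda$-algebra maps
$$\alpha:\mathcal P^*\to\Lambda,\quad (f,g)\mapsto f(0),\qquad\qquad \beta:\mathcal P^*\to\Lambda((t)),\quad (f,g)\mapsto g .$$

Embed $\Lambda[[t]]$ diagonally in $\mathcal P^*$, and let $e_i=(0,qt^{-i})$, which has degree $-2i$. Then
$$\mathcal P^*=\Lambda[[t]]\oplus\bigoplus_{i\ge0}\Lambda e_i. \tag{1}$$
Indeed, given $(f,g)$, lift $f$ to $\tilde f\in\Lambda[[t]]$ and write $g-\tilde f=qh$. There is exactly one lift for which $h\in\Lambda[t^{-1}]$.

Products of flat modules over the coherent ring $\Lambda$ are flat. Hence $\Lambda[[t]]$, $\Lambda((t))$ and $\mathcal P^*$ are flat over $\Lambda$.

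Let $\theta:MU\to MU^{tS^1}$ be the map of homotopy ring spectra given by the complex orientation
$$w^{-1}\prod_{i=0}^{p-1}\bigl(x+_F[i](t)\bigr)=x+\cdots. \tag{2}$$
Together with the unit map on the right-hand factor, $\theta$ induces a ring map $\bar\theta:MU_*MU\to\Lambda((t))$. For any spectrum $Z$, the map $MU_*Z\to\Lambda((t))\otimes MU_*Z$ induced by $\theta$ is $(\bar\theta\otimes1)\psi$, where $\psi$ is the coaction. In particular $\theta(v_j)\equiv v_j$ modulo $I_j$.

### The operation

Let $L$ be the identity or one of the $L_m$. Let $W_L$ be the even part of
$$(LMU)^*(X)=MU_{-*}(LS\wedge DX).$$
It is a comodule and a nonunital commutative $\Lambda$-algebra. It is nilpotent because $X$ is finite and connected.

**Proposition 3.1.** *There are functions*
$$\tilde P:\Lambda^{2d}\to\mathcal P^{2pd},\qquad \tilde P:W_L^{2d}\to(\mathcal P^*\otimes W_L)^{2pd}\qquad(d\in\mathbb Z)$$
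*and an element $\epsilon\in\mathcal P^0$ with the following properties.*

(a) *$\tilde P$ commutes with the maps $W_{\mathrm{id}}\to W_{L_m}\to W_{L_{m-1}}$.*

(b) *$\tilde P(az)=\tilde P(a)\tilde P(z)$ for homogeneous $a\in\Lambda$ and $z\in W_L$.*

(c) *For $z,z'\in W_L^{2d}$,*
$$\tilde P(z+z')=\tilde P(z)+\tilde P(z')+\epsilon\otimes\sum_{0<i<p}\tfrac1p\tbinom pi z^iz'^{\,p-i}.$$

(d) *For $z\in W_L^{2d}$, we have $(\alpha\otimes1)\tilde P(z)=z^p$ and $(\beta\otimes1)\tilde P(z)=w^d(\bar\theta\otimes1)\psi(z)$. For $a\in\Lambda^{2d}$, we have $\alpha\tilde P(a)=a^p$ and $\beta\tilde P(a)=w^d\theta(a)$.*

*Proof.* **Step 1: Quillen's formula.** For a spectrum $N$, let
$$P:MU^{2d}(N)\to MU^{2pd}\bigl((N^{\wedge p})_{hC_p}\bigr)$$
be the tom Dieck–Quillen power operation [Q], [BMMS, Chapter VIII]. It is natural and multiplicative, and $P(u)$ restricts to $u^{\wedge p}$. It satisfies
$$P(u+u')=P(u)+P(u')+\operatorname{tr}\lambda,$$
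where $\lambda\in MU^*(N^{\wedge p})$ is a sum of representatives for the $C_p$-orbits of nonconstant words of length $p$ in $u,u'$.

Let $\Delta:N\to(N^{\wedge p})^{tC_p}$ be the Tate diagonal, which is natural and lax symmetric monoidal [NS, III.1 and III.3]. On suspension spectra it is induced by the diagonal of spaces: by the Yoneda lemma, it suffices to check this on $S^0$.

Regard $\mu\in MU^k((N^{\wedge p})_{hC_p})$ as an equivariant map $N^{\wedge p}\to\Sigma^kMU$, and put $\tau\mu=\mu^{tC_p}\circ\Delta$. We claim that
$$\tau P(u)=w^d\theta(u)\quad\text{in }(MU^{tC_p})^*(N),\qquad u\in MU^{2d}(N). \tag{3}$$
The operation $\tau P$ is natural and multiplicative. It sends the orientation $x\in MU^2(\mathbb{CP}^\infty)$ to $\prod_{i=0}^{p-1}(x+_F[i](t))$ [Q]. So it multiplies the generator of $MU^2(S^2)$ by $w$. Consequently the operations $w^{-d}\tau P$ are induced by a single ring map $MU\to MU^{tC_p}$. That map has the orientation (2), which proves (3).

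For $a\in\Lambda^{2d}$, define $\tilde P(a)=(P(a),w^d\theta(a))$. This lies in $\mathcal P^{2pd}$ by (3).

**Step 2: universal classes.** As in the theory of Tate coalgebras [K], [He], consider the functor
$$G(N)=(N^{\wedge p})^{hC_p}\times_{(N^{\wedge p})^{tC_p}}N.$$
An equivariant map $\mu:N^{\wedge p}\to MU$, a map $\sigma:N\to MU^{tS^1}$, and a homotopy from $\tau\mu$ to the image of $\sigma$ together induce a map of pullbacks $G(N)\to\mathcal P$. On function spectra, this construction is a $\mathcal P$-linear map
$$\operatorname{map}\bigl((N^{\wedge p})_{hC_p},MU\bigr)\times_{\operatorname{map}(N,MU^{tC_p})}\operatorname{map}(N,MU^{tS^1})\longrightarrow\operatorname{map}(G(N),\mathcal P),$$
natural in $N$.

Let $N$ be a finite wedge of even suspensions of $MU$. Then $(MU^{tC_p})^*(N)$ vanishes in odd degrees, because $MU_*N$ is free on even generators. By the Mayer–Vietoris sequence, an even-degree homotopy class in the source above is the same as a compatible pair of cohomology classes $(\mu,\sigma)$. No choice of homotopy is involved.

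By (3), each $u\in MU^{2d}(N)$ gives a compatible pair $(P(u),w^d\theta(u))$. We obtain a class $\xi_u\in\mathcal P^{2pd}(G(N))$, natural in $N$. Comparing pairs gives
$$\xi_{au}=\tilde P(a)\,\xi_u. \tag{4}$$

The class $\xi_{u+u'}-\xi_u-\xi_{u'}$ comes from the pair $(\operatorname{tr}\lambda,0)$. Suppressing suspensions, the equivariant map $\operatorname{tr}\lambda$ factors as
$$N^{\wedge p}\to J\to MU,\qquad J=\operatorname{map}(C_{p+},MU)\simeq C_{p+}\wedge MU,$$
where the first map is adjoint to $\lambda$ and the second is the fold map. We have $J^{tC_p}=0$ and $J^{hC_p}=MU$. So the fold map induces an $MU$-module map $\epsilon:MU\to\mathcal P$, and
$$\xi_{u+u'}-\xi_u-\xi_{u'}=\bigl(G(N)\to N^{\wedge p}\xrightarrow{\ \lambda\ }MU\xrightarrow{\ \epsilon\ }\mathcal P\bigr). \tag{5}$$

**Step 3: localization.** There is a natural fibre sequence
$$(N^{\wedge p})_{hC_p}\to G(N)\to N .$$
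Since $L$ is smashing, the two outer functors preserve $L$-local objects and $L$-equivalences. Hence so does $G$. Therefore $G(N)\to G(LN)$ is an $L$-localization, and $G(LN)\simeq LG(N)$.

The diagonal of $X$ gives a section $s:\Sigma^\infty X\to G(\Sigma^\infty X)$. For $z:\Sigma^\infty X\to LN$ and $\xi\in\mathcal P^k(G(N))$, let $\xi(z)$ be the composite
$$\Sigma^\infty X\xrightarrow{\ s\ }G(\Sigma^\infty X)\xrightarrow{G(z)}G(LN)\simeq LG(N)\xrightarrow{L\xi}\Sigma^kL\mathcal P .$$
By flatness, $\xi(z)$ lies in $(L\mathcal P)^*(X)=\mathcal P^*\otimes(LMU)^*(X)$. It is $\mathcal P^*$-linear in $\xi$, natural in $N$, and compatible with further localization.

Take $N=\Sigma^{2d}MU$ and define $\tilde P(z)=\xi_{\mathrm{id}}(z)$. Then (a) holds, and (b) follows from (4). Property (c) follows from (5), applied to the two projections of $N\vee N$.

Finally, the image of $\xi_u$ in $MU$-cohomology is $u^{\wedge p}$ composed with $G(N)\to N^{\wedge p}$. Its image in $MU^{tS^1}$-cohomology is $w^d\theta(u)$ composed with $G(N)\to N$. This gives (d). ∎

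The next lemma says that in low degrees $\tilde P$ divides by $v_j$.

**Lemma 3.2.** *Let $j\ge1$ and $1\le d<\nu_{j+1}$. Let $\mathfrak a\supseteq I_j$ be a proper homogeneous ideal such that $w^d\tilde P(a)\in\mathfrak a\mathcal P^*$ for all homogeneous $a\in\mathfrak a$. Then $\mathfrak a$ contains no power of $v_j$.*

*Proof.* Suppose $v_j^b\in\mathfrak a$ with $b\ge1$ minimal. Using (1), write
$$w^d\tilde P(v_j^b)=r+\sum h_ie_i,\qquad r\in\Lambda[[t]].$$
By hypothesis every $h_i$ lies in $\mathfrak a$. Applying $\alpha$ gives $r(0)=0$, since $d\geq 1$. Applying $\beta$ gives
$$w^{d-b(p^j-1)}\,\theta(v_j)^b=r+q\sum_{i\ge0}h_it^{-i}. \tag{6}$$
Note that $d\le\nu_{j+1}-1=p\nu_j\le2(p^j-1)$.

*Case $b\ge2$.* Reduce (6) modulo $I_j$. The lowest term on the left is a unit times $v_j^bt^e$, with $e\le0$. The series $r$ has only positive powers of $t$, and the lowest coefficient of $q$ is $v_j$. Since $\Lambda/I_j$ is a domain, some $h_i$ is a unit times $v_j^{b-1}$ modulo $I_j$. This contradicts the minimality of $b$.

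*Case $b=1$.* Apply the augmentation $\Lambda\to\mathbb Z_{(p)}$ to all coefficients. We first compute the image of $\theta(v_j)$, setting $t=1$.

The formal group law classified by $\theta$ now has exponential $x\prod_{i=1}^{p-1}(1+x/i)$, which is $x-x^p$ modulo $p$. Its logarithm is therefore integral and congruent to $\sum_i x^{p^i}$ modulo $p$. Let $\ell_i\equiv1$ be the coefficient of $x^{p^i}$ in this logarithm. Hazewinkel's formula
$$v_j=p\ell_j-\sum_{0<i<j}\ell_iv_{j-i}^{p^i}$$
shows inductively that the image of $\theta(v_j)$ is congruent to $p$ modulo $p^2$.

Restoring $t$ by homogeneity, the left side of (6) becomes a unit times $p\,t^e$, where
$$e=(p-1)d-p(p^j-1)\le0.$$
The series $q$ becomes $p$. So the degree-zero element $h_{-e}\in\mathfrak a$ is a unit, a contradiction. ∎

## 4. The filtration theorem

Call a graded submodule $A\subseteq W_L$ *closed* if it is a subcomodule, is closed under products, and satisfies $\tilde P(A)\subseteq\mathcal P^*\otimes A$. Flatness of $\mathcal P^*$ makes the last condition meaningful. It also shows that the kernels and images of the maps in Proposition 3.1(a) are closed.

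**Theorem 4.1.** *Let $B\subseteq A\subseteq W_L$ be closed, with $A$ small. Then $A/B$ has a finite filtration in which each quotient has the form $\Lambda/I_j$, on a generator of degree at least $2\nu_j$.*

*Proof.* We use repeatedly that $\psi(z)-1\otimes z$ is a sum of terms $\gamma\otimes z'$ with $|z'|>|z|$.

**Step 1: $A$ is generated in positive degrees.** Let $V=A/\Lambda A^{>0}$. Suppose $V\ne0$, and let $2d\le0$ be its top degree. For $z\in A^{2d}$, write the image of $\tilde P(z)$ in $\mathcal P^*\otimes V$ as
$$r+\sum e_i\otimes h_i,\qquad r\in\Lambda[[t]]\otimes V.$$
Since $|h_i|=2pd+2i$, we have $h_i=0$ for $i>i_0:=-(p-1)d$.

By Proposition 3.1(d), $\beta\otimes1$ sends this element to $w^d\otimes z$. Compare coefficients of $t^{-i_0}$.

- If $d<0$, we get $((p-1)!)^dz=ph_{i_0}$ in $V$.
- If $d=0$, applying $\alpha\otimes1$ shows that $r$ has constant term $z^p$. So $z=z^p+ph_0$ in $V$. Applying this to $z,z^p,z^{p^2},\dots$ and using nilpotence, we get $z\in pV$.

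In both cases $V^{2d}=pV^{2d}$, contrary to Nakayama's lemma.

**Step 2: good elements.** Assume $B\ne A$. Call $z\in A\setminus B$ of degree $2d>0$ *good* if:

1. $zA\subseteq B$;
2. $z$ is primitive in the comodule $A/B$;
3. $\tilde P(z)=w^d\otimes z$ in $\mathcal P^*\otimes A/B$.

We have the following criterion.

$(*)$ *Condition 3 follows from condition 2 if $z$ lies in a closed $A'$, with $B\subseteq A'\subseteq A$, such that $A'/B$ vanishes in degrees $\ge2pd$.*

Indeed, the $e_i$-components of $\tilde P(z)\in\mathcal P^*\otimes A'/B$ then vanish for degree reasons. So $\tilde P(z)$ lies in $\Lambda[[t]]\otimes A'/B$. The map $\beta\otimes1$ is split injective there, and it sends $\tilde P(z)$ to $w^d\otimes z$.

Good elements exist. Take $z\in A\setminus B$ of maximal degree. Step 1 shows that $|z|>0$ and gives condition 1. Condition 2 holds by maximality of the degree. Condition 3 follows from $(*)$ with $A'=A$.

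Let $z$ be good, of degree $2d$. By Proposition 3.1(b) and (c), $B+\Lambda z$ is closed. The proper ideal
$$\mathfrak a(z)=\{a\in\Lambda:az\in B\}$$
is invariant, by condition 2. For homogeneous $a\in\mathfrak a(z)$ we have
$$0=\tilde P(az)=w^d\tilde P(a)\otimes z\quad\text{in }\mathcal P^*\otimes A/B.$$
By flatness, $w^d\tilde P(a)\in\mathfrak a(z)\mathcal P^*$. Lemma 3.2 now gives:

$(**)$ *If $\mathfrak a(z)$ contains $I_j$ and a power of $v_j$, then $d\ge\nu_{j+1}$.*

For $j=0$ this holds trivially, since $\nu_1=1$. In particular, $I_j\subseteq\mathfrak a(z)$ implies $d\ge\nu_j$.

**Step 3: a good element with prime annihilator.** Degrees in $A$ are bounded above. So there is a largest $j\geq 0$ such that $I_j\subseteq\mathfrak a(z)$ for some good $z$. We claim that $\mathfrak a(z)=I_j$ for every such $z$.

Otherwise, by (F1), there is such a $z$ with $v_j^b\in\mathfrak a(z)$ for some $b$. Choose the pair $(z,b)$ with $b$ minimal, and let $|z|=2d$. Then $b\ge2$ by maximality of $j$, and $d\ge\nu_{j+1}$ by $(**)$.

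The element $z'=v_jz$ is not in $B$. It satisfies condition 1, and it satisfies condition 2 because $v_j$ is primitive modulo $I_j$. Its degree is $2d'$ with $d'=d-(p^j-1)$, and
$$pd'-d=(p-1)d-p(p^j-1)\ge p-1>0 .$$
Thus $d'>0$, and $(*)$ applies to $z'$ with $A'=B+\Lambda z$. So $z'$ is good. But $\mathfrak a(z')$ contains $I_j$ and $v_j^{b-1}$, contrary to the choice of $b$. This proves the claim.

We have found a closed module $B+\Lambda z$ with $(B+\Lambda z)/B\cong\Lambda/I_j$, where $|z|\ge2\nu_j$ and $|z|>0$. Replace $B$ by it and repeat. Each step enlarges $B^{>0}$ inside the finitely generated $\mathbb Z_{(p)}$-module $A^{>0}$, so the process reaches $A$. ∎

Say that a module has *defect at most $c$* if it has a finite filtration whose quotients are modules $\Lambda/I_j$ on generators of degree at least $2\nu_j-c$.

**Corollary 4.2.** *Let $m\geq1$ and $K_m=\ker\bigl(MU^*X\to(L_mMU)^*X\bigr)$. The modules $MU^*X$, $K_m$ and $MU^*X/K_m$ have defect at most $1$. There is an exact sequence*
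$$0\to T'_m\to T_m\to K_m\to0$$
*in which $T'_m$ has defect at most $0$.*

*Proof.* For the first statement, apply Theorem 4.1 with $L=\mathrm{id}$, to $X$ for the even parts and to $\Sigma X$ for the odd parts.

Let $B\subseteq A\subseteq(L_{m-1}MU)^*X$ be the images of $MU^*X$ and $(L_mMU)^*X$ respectively. Consider the map of cofibre sequences from $\Gamma_{m+1}\to\mathrm{id}\to L_m$ to $\Gamma_m\to\mathrm{id}\to L_{m-1}$.

The images of $M_{m+1}$ in $M_m$ and in $MU^*X$ are $T_m$ and $K_m$. So $T_m$ maps onto $K_m$. The kernel $T'_m$ is the image of $A$ under the boundary map $(L_{m-1}MU)^*X\to M_m^{*+1}$. That boundary map has kernel $B$. Hence $T'_m$ is $A/B$ with degrees raised by one.

By Lemma 2.1(a), $A/B$ is small. Since $B$ is small, so is $A$. Theorem 4.1 for $L=L_{m-1}$, applied to $X$ and $\Sigma X$, shows that $A/B$ has defect at most $1$. So $T'_m$ has defect at most $0$. ∎

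## 5. Proof of Theorem C

Fix $n\ge1$ and put $\kappa=2\nu_n$. Let $R=BP\langle n-1\rangle$, the $MU$-module obtained by killing the $\chi_i$ and $v_n,v_{n+1},\dots$.

For a $\Lambda$-module $V$, let $H_s^k(V)$ be the part of $\operatorname{Tor}_s^\Lambda(R^*,V)$ of internal degree $k+s$. Thus $k$ is the total cohomological degree. Connecting homomorphisms have the form $H_s^k\to H_{s-1}^{k+1}$. Differentials in the Tor spectral sequence have the form $H_s^k\to H_{s-r}^{k+1}$, with $r\ge2$.

**Lemma 5.1.** *If $V$ has defect at most $c$, then $H_s^k(V)=0$ for $s\ge1$ and $k<\kappa+s-c$.*

*Proof.* It suffices to treat $\Lambda/I_j$ on a generator of degree $g\ge2\nu_j-c$. Use its Koszul resolution.

For $j\le n$ the higher Tor groups vanish. For $j>n$, Tor is an exterior algebra over $\mathbb F_p$, shifted by $g$. It has one generator in $\operatorname{Tor}_1$ of total degree $-(2p^i-1)$ for each $i$ with $n\le i<j$. So $\operatorname{Tor}_s$ vanishes unless $j-s\ge n$, and then its lowest total degree is
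$$g-\sum_{i=j-s}^{j-1}(2p^i-1)\ \ge\ 2\nu_{j-s}+s-c\ \ge\ \kappa+s-c. \qquad∎$$

**Lemma 5.2.** *We have $H_s^k(T_m)=0$ for $m\ge1$, $s\ge1$ and $k\le\kappa$.*

*Proof.* By Corollary 4.2 and Lemma 5.1, this vanishing holds for $T'_m$. It also holds for $K_m$, except possibly when $(s,k)=(1,\kappa)$.

For that case, consider the exact sequence
$$H_2^{\kappa-1}(MU^*X/K_m)\to H_1^\kappa(K_m)\to H_1^\kappa(MU^*X).$$
The first group vanishes by Lemma 5.1.

The last group appears in the spectral sequence $H_s^k(MU^*X)\Rightarrow R^k(X)$. It supports no differential, since $s=1$. It receives none, since $H_s^{\kappa-1}(MU^*X)=0$ for $s\ge1$ by Lemma 5.1. By (F2), the edge map onto $R^\kappa(X)$ is surjective. So nothing survives in positive filtration in total degree $\kappa$. Hence $H_1^\kappa(MU^*X)=0$. ∎

*Proof of Theorem C.* Let $m\ge n$ and $U_m=\ker(M_{m+1}\to M_m)$. By (F3) there are exact sequences
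$$0\to T_m\to M_m\to M_m/T_m\to0,$$
$$0\to M_m/T_m\to v_m^{-1}M_m\to U_m\to0,$$
$$0\to U_m\to M_{m+1}\to T_m\to0,$$
where the map $v_m^{-1}M_m\to U_m$ raises degree by one. Since $v_m$ acts as zero on $R^*$, all the groups $H_s^k(v_m^{-1}M_m)$ vanish.

Let $s\ge1$ and $k\le\kappa$. Lemma 5.2 gives $H_s^k(T_m)=0$ and $H_{s+2}^{k-1}(T_m)=0$. The three sequences therefore yield
$$H_s^k(M_m)\hookrightarrow H_s^k(M_m/T_m)\cong H_{s+1}^k(U_m)\hookrightarrow H_{s+1}^k(M_{m+1}).$$
Iterating, $H_s^k(M_n)$ embeds in $H_{s+m-n}^k(M_m)$ for every $m\ge n$.

Take $m$ large. Each filtration quotient in Lemma 2.1(b) is extended from a module over $\mathbb Z_{(p)}[v_1,\dots,v_{m-1}]$. Its Tor groups with $R^*$ are thus computed by a Koszul complex on the $m-n$ elements $v_n,\dots,v_{m-1}$. So $H_{s+m-n}^k(M_m)=0$. We conclude that
$$H_s^k(M_n)=0\qquad(s\ge1,\ k\le\kappa).$$

Apply (F4) to $Z=\Gamma_nS\wedge DX$. This gives a spectral sequence $H_s^k(M_n)\Rightarrow(\Gamma_nR)^k(X)$. In degrees $k\le\kappa$ only $s=0$ contributes. Therefore the composite $M_n\to R^*\otimes M_n\to(\Gamma_nR)^*(X)$ is onto in those degrees. ∎

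## 6. Proof of Theorem A

Homology commutes with filtered colimits, so we may assume that $X$ is a finite complex. Its unreduced $BP$-homology is the sum of the reduced homologies of its components and of copies of $BP_*$. The assertions are clear for $BP_*$. So we may assume that $X$ is connected and that $x$ is a reduced class. After suspending, we may assume $k=n$.

Let $R=BP\langle n-1\rangle$ as before. By (F3) and (F4),
$$\pi_*\Sigma^n\Gamma_nR=\mathbb Z_{(p)}[v_1,\dots,v_{n-1}]/(p^\infty,v_1^\infty,\dots,v_{n-1}^\infty).$$
This is a sum of copies of $\mathbb Q/\mathbb Z_{(p)}$, indexed by the monomials in $v_1,\dots,v_{n-1}$ with all exponents negative. The copy indexed by $(v_1\cdots v_{n-1})^{-1}$ is $\pi_{-\delta}\Gamma_nR$, where
$$\delta=n+\sum_{i=1}^{n-1}2(p^i-1)=2\nu_n-n.$$

For any spectrum $Z$, the module structure gives a Kronecker pairing
$$BP_i(Z)\times(\Gamma_nR)^{i+\delta}(Z)\to\pi_{-\delta}\Gamma_nR=\mathbb Q/\mathbb Z_{(p)}.$$
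It defines a map $\Sigma^\delta\Gamma_nR\to IBP$. Here $IBP$ is the Brown–Comenetz dual of $BP$, so that $IBP^i(Z)=\operatorname{Hom}(BP_iZ,\mathbb Q/\mathbb Z_{(p)})$.

On $\pi_{-i}$ this map is the $\mathbb Q/\mathbb Z_{(p)}$-dual of the surjection $BP_i\to R_i$. It is therefore always injective, and it is bijective for $i<2p^n-2$. So its cofibre $C$ has homotopy only in degrees $\le-(2p^n-2)$. Since $n<2p^n-2$ and $X$ is a space, $C^n(X)=0$. Thus
$$(\Gamma_nR)^{2\nu_n}(X)\to\operatorname{Hom}(BP_nX,\mathbb Q/\mathbb Z_{(p)})$$
is onto.

As $x\ne0$, some class in $(\Gamma_nR)^{2\nu_n}(X)$ pairs nontrivially with $x$. By Theorem C, that class lifts to $y\in(\Gamma_nMU)^{2\nu_n}(X)$. Pair with $y$ and set the $\chi_i$ equal to zero. This gives a degree-shifting $BP_*$-linear map
$$\phi:BP_*(X)\to BP_*/I_n^\infty$$
such that $\phi(x)$ is nonzero modulo $(v_n,v_{n+1},\dots)$.

Every nonzero submodule of $BP_*/I_n^\infty$ meets the submodule annihilated by $I_n$. That submodule is a shift of the domain $BP_*/I_n$. So every $a\notin I_n$ acts injectively on $BP_*/I_n^\infty$. Hence $ax=0$ implies $a\in I_n$.

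Finally, $\phi(x)$ is nonzero in $BP\langle n\rangle_*/I_n^\infty$, which embeds in $E(n)_*/I_n^\infty$. So $x$ is nonzero in $E(n)_*\otimes_{BP_*}BP_*X=E(n)_*X$. ∎

## 7. Proof of Theorem B

This section uses from §§3–6 only the fact that $MU^*X$ has defect at most $1$. That case of Corollary 4.2 is the complex cobordism form of [BJW, Theorem 21.12].

**Lemma 7.1.** *For every pointed space $X$ and every $m\geq 0$, the map $(\Gamma_{m+1}MU)_k(X)\to(\Gamma_mMU)_k(X)$ is zero for $k<m$.*

*Proof.* We may assume that $X$ is finite. Then $\Sigma^\infty X$ is a wedge of copies of $S$ and of suspension spectra of connected complexes. For $S$ the map is zero in all degrees by (F3). So assume that $X$ is connected.

Apply (F4) to $DX$, obtaining
$$\operatorname{Ext}^s_\Lambda(MU^*X,\pi_*\Gamma_mMU)\Rightarrow(\Gamma_mMU)_*(X).$$
Filter $MU^*X$ by modules $\Lambda/I_j$ on generators of degree $g\ge2\nu_j-1$. By (F5), such a quotient contributes to $s>0$ only if $j>m$ and $s=j-m$.

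In that case the contribution is cyclic. It is generated by the dual of the top Koszul generator, which has internal homological degree $g-2\nu_j+2j$. To obtain the total homological degree, subtract $s=j-m$ and the shift $m$ in (F3). The result is
$$g-2\nu_j+j\ \ge\ j-1\ \ge\ m .$$

So for $k<m$, the edge map embeds $(\Gamma_mMU)_k(X)$ in $\operatorname{Hom}_\Lambda(MU^*X,\pi_*\Gamma_mMU)$, which has no $v_m$-torsion. By (F3), the image of the map in the lemma is $v_m$-power torsion. It is therefore zero. ∎

*Proof of Theorem B.* We follow the Hopkins–Ravenel argument [Ra2, §8.6], keeping track of degrees.

Let $\mathbb I$ be the fibre of $S\to MU$. Then $\mathbb I^{\wedge i}$ is $i$-connective, and $MU\wedge\mathbb I^{\wedge i}$ is a wedge of spectra $\Sigma^dMU$ with $d\ge i$. By Lemma 7.1, if $k-i<l$, the map
$$\mathbb I^{\wedge i}\wedge\Gamma_{l+1}Y\to\mathbb I^{\wedge i}\wedge\Gamma_lY$$
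is zero on $MU_k$. This gives:

$(\dagger)$ *If $k-i<l$, the image in $\pi_k(\mathbb I^{\wedge i}\wedge\Gamma_lY)$ of any element of $\pi_k(\mathbb I^{\wedge i}\wedge\Gamma_{l+1}Y)$ lifts to $\pi_k(\mathbb I^{\wedge(i+1)}\wedge\Gamma_lY)$.*

Fix $k$ and $m>\max(k,0)$. The spectra $Z$ for which $\mathbb I^{\wedge s}\wedge Z\to Z$ is null for some $s$ form a thick subcategory containing all $MU$-modules. By (F3), we can choose $s>\max(k,0)$ such that $\mathbb I^{\wedge s}\wedge L_{m-1}S\to L_{m-1}S$ is null. Then $\mathbb I^{\wedge s}\wedge L_{m-1}Y\to L_{m-1}Y$ is also null.

Let $a$ lie in the image of $\pi_k\Gamma_{m+s}Y\to\pi_k\Gamma_mY$. Applying $(\dagger)$ $s$ times, we lift $a$ to $\pi_k(\mathbb I^{\wedge s}\wedge\Gamma_mY)$. Since $\pi_k(\mathbb I^{\wedge s}\wedge Y)=0$, this lift is the boundary of a class in $\pi_{k+1}(\mathbb I^{\wedge s}\wedge L_{m-1}Y)$. That class maps to zero in $\pi_{k+1}L_{m-1}Y$. So $a=0$.

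Thus each tower $\{\pi_k\Gamma_mY\}_m$ is pro-zero, with bounds independent of $X$. Hence $\operatorname{holim}\Gamma_mY=0$, which means that $Y\simeq\operatorname{holim}L_nY$.

Finally, let $k<n$. An element of the kernel of $\pi_kY\to\pi_kL_nY$ comes from $\pi_k\Gamma_{n+1}Y$. Apply $(\dagger)$ with $l=n-i$ for $i=0,\dots,n$. This lifts the element to $\pi_k(\mathbb I^{\wedge(n+1)}\wedge Y)$, which is zero. ∎
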